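\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Bv}{\overline{B}{}_v^{\circ}}
\newcommand{\Do}{\overline{D}{}^{\circ}}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\newtheorem{ithm}{Theorem}[section]
\newtheorem{icor}[ithm]{Corollary}
\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
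\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{para}[subsubsection]{}

\title{On the weight-monodromy conjecture and $\ell$-independence for fibred threefolds over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the weight-monodromy conjecture for every smooth projective threefold over a $p$-adic field which is covered by curves or surfaces not of general type. This includes all threefolds of Kodaira dimension $1$ or $2$ and all fibred Calabi--Yau threefolds, with no condition on $p$ or on the reduction. For these threefolds the Frobenius-semisimplified Weil--Deligne representation in each degree is then independent of $\ell$. The main step is a vanishing theorem for the cohomology of a curve with coefficients in the tensor square of the Tate module of an abelian scheme. We obtain it from an energy identity on the reduction graph of the curve, whose terms are non-negative by the positivity of Rosati involutions, monodromy pairings and N\'eron--Tate heights.
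\end{abstract}

\section{Introduction}
Fix a finite extension $K$ of $\Q_p$ with residue field $k=\mathbb{F}_q$, and a prime $\ell\neq p$. Write $G_K$ for the Galois group of an algebraic closure $\Kb$, and $W_K^+$ for the set of elements of $G_K$ inducing a non-negative power of the geometric Frobenius of $k$.

Let $X$ be smooth and projective over $K$. Two conjectures describe the action of $G_K$ on $H^i(X_{\Kb},\Q_\ell)$. The weight-monodromy conjecture \cite{HodgeI} says that the monodromy filtration is the weight filtration shifted by $i$. The conjecture on $\ell$-independence, which goes back to \cite{ST}, says that the associated Weil--Deligne representation does not depend on $\ell$. The \emph{alternating sum} over $i$ of the traces of $\sigma\in W_K^+$ is known to be independent of $\ell$. This is due to Ochiai \cite{Ochiai}, and was extended to correspondences by T.~Saito \cite{TSaito} and to rigid spaces by Mieda \cite{Mieda}. Such a sum does not separate the degrees, and it does not see the monodromy operator. Both conjectures are known for $\dim X\le 2$ (\cite{RZ}, \cite{deJong}, \cite{TSaito}) and are open in general for $\dim X=3$.

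We say that a threefold $X$ is \emph{covered by curves or surfaces not of general type} if there exist a smooth projective threefold $X'$ over $\Kb$, a dominant rational map $X'\dashrightarrow X_{\Kb}$, and a surjective morphism from $X'$ to a curve or a surface whose geometric generic fibre is connected and not of general type. The main result is as follows.

\begin{ithm}[Theorem \ref{thm:wm}, Theorem \ref{thm:ind}]\label{main}
Let $X$ be a smooth projective geometrically connected threefold over $K$ which is covered by curves or surfaces not of general type. Then for every $i$:
\begin{enumerate}
\item The weight-monodromy conjecture holds for $H^i(X_{\Kb},\Q_\ell)$, for every $\ell\neq p$.
\item For $\sigma\in W_K^+$, the trace of $\sigma$ on $H^i(X_{\Kb},\Q_\ell)$ is an integer independent of $\ell$.
\item The Frobenius-semisimplified Weil--Deligne representation of $H^i(X_{\Kb},\Q_\ell)$ is independent of $\ell$. In particular, so are the local Euler factor and the conductor.
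\end{enumerate}
\end{ithm}

\begin{icor}
The conclusions of Theorem \ref{main} hold in each of the following cases:
\begin{itemize}
\item The Kodaira dimension of $X$ is $-\infty$, $1$ or $2$.
\item The canonical class of $X$ is numerically trivial, and $X_{\Kb}$ has a surjective morphism onto a curve or a surface.
\end{itemize}
\end{icor}

Indeed, a threefold of Kodaira dimension $-\infty$ is uniruled (Miyaoka--Mori), and in the other cases one uses the Iitaka fibration or the adjunction formula. The uniruled case reduces at once to surfaces; the others are the point of this paper. The new assertion in Theorem \ref{main} is (i). Part (ii) follows quickly from theorems of Tankeev \cite{Tankeev} and T.~Saito, and (iii) follows from (i) and (ii). We do not treat threefolds of general type, threefolds of Kodaira dimension $0$ without a covering family as above, or the case $\ell=p$.

Beyond dimension $2$, the weight-monodromy conjecture has been proved under conditions on the special fibre or for special varieties. The closest result is that of T.~Ito \cite{Ito3}. He treats threefolds with a projective strictly semistable model in which $H^2$ of each component of the special fibre is spanned by divisors. Other cases are $p$-adically uniformized varieties (\cite{ItoU}, \cite{deShalit}), set-theoretic complete intersections in toric varieties \cite{Scholze} and in abelian varieties \cite{Wear}, hyper-K\"ahler varieties \cite{ItoZou}, and varieties whose logarithmic special fibre lifts to characteristic $0$ \cite{Nakkajima}. There is also a local version for nearby cycles \cite{HZ}.

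Like \cite{RZ}, \cite{MSaito} and \cite{Ito3}, our proof rests on positivity. The difficulty is that no polarization is known on the transcendental part of $H^2$ of the strata of a semistable threefold. We avoid these strata by working with sheaves on a semistable model of the base curve. A counterexample would give an extension of a character by a summand of $V_\ell A\otimes V_\ell A$, where $A$ is an abelian scheme over an open curve. Its monodromy along the components of the special fibre is a section over the reduction graph. For the sheaves that we need, this section takes values in spaces controlled by homomorphisms of abelian varieties. We show that it is harmonic, so that it has zero energy, and deduce that the extension splits. Harmonic cochains were used for local systems on $p$-adically uniformized varieties in \cite{Schneider2} and \cite{deShalit}. Here the base curve is arbitrary and the local system may degenerate along the special fibre. The degeneration produces the height terms, and it requires the inequality of Lemma \ref{lem:edge}.

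The paper is arranged as follows. In \S\ref{sec:three} we reduce the conjecture for a threefold to the injectivity of the monodromy operator in one weight. In \S\ref{sec:heights} we express the N\'eron--Tate height as a sum of local monodromies; this is essentially known, but we need the sign. In \S\ref{sec:abelian} we construct rational structures and positive forms at the special points and on the components of a semistable curve. The vanishing theorem is proved in \S\ref{sec:vanishing}. In \S\ref{sec:admissible} we check its hypothesis for the sheaves coming from elliptic curves, abelian surfaces and K3 surfaces. Theorem \ref{main} is deduced in \S\ref{sec:final}.

\bigbreak
\noindent\textbf{Notation}\ \,
Put $\Lambda=\overline{\Q}_\ell$. Sheaves, cohomology and Tate modules $V_\ell$ have coefficients in $\Lambda$. For $X$ over $K$, we write $H^i(X)$ for $H^i(X_{\Kb},\Lambda)$. A bar over a $k$-scheme denotes base change to $\overline{k}$. The letter $F$ denotes the geometric Frobenius or a lift of it, and $M^{[\alpha]}$ is the generalized $\alpha$-eigenspace of $F$ on $M$.

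\bigbreak
\noindent\textbf{Convention on Tate twists}\ \,
We fix an isomorphism of groups $\Z_\ell(1)\cong\Z_\ell$. We use it to regard Weil pairings as $\Lambda$-valued and logarithms $N$ of monodromy as endomorphisms. Thus $NF=qFN$, and $N$ maps $M^{[\alpha]}$ to $M^{[\alpha/q]}$.

\section{The monodromy operator of a threefold}\label{sec:three}
\subsection{Monodromy-pure representations}
\begin{para}
Let $M$ be a subquotient of some $H^i(X)(n)$, with monodromy operator $N$. The eigenvalues of $F$ are Weil numbers, so $M=\bigoplus_w M_w$ is graded by weights. We call $M$ \emph{monodromy-pure of weight $i$} if $N^r\colon M_{i+r}\to M_{i-r}$ is bijective for all $r\ge0$. The weight-monodromy conjecture asserts this for $H^i(X)$. The property passes to direct summands and tensor products. It holds for $H^i(X)$ when $i\le 2$ (\cite{RZ}, \cite{deJong} and the Lefschetz theorems), and by duality for every $i\ne3$ when $X$ is a threefold.

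We say that $M$ satisfies $(\mathrm{I}_w)$ if $N$ is injective on $M_w$. This property passes to subrepresentations and extensions, and it holds if $M$ is monodromy-pure of weight $w-1$. All of these notions are unchanged by a finite extension of $K$. We make such extensions freely until \S\ref{subsec:ind}.
\end{para}

\subsection{Reduction to weight four}
\begin{lem}\label{lem:four}
Let $X$ be a smooth projective threefold. If $H^3(X)$ satisfies $(\mathrm{I}_4)$, then it is monodromy-pure of weight $3$.
\end{lem}
\begin{proof}
The weights of $M=H^3(X)$ lie in $[0,6]$, and $\dim M_4=\dim M_2$ by duality. So it suffices to show that $N^3\colon M_6\to M_0$ and $N^2\colon M_5\to M_1$ are bijective. These cases are known (cf.\ \cite[2.13]{RZ}, \cite{Ito3}), and we recall the argument. By \cite{deJong} we may assume that $X$ has a projective strictly semistable model. Let $Y^{(m)}$ be the disjoint union of the $(m+1)$-fold intersections of components of its geometric special fibre. By the weight spectral sequence, $M_0$ and $M_1$ are the cokernels of the alternating sums of restrictions
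\[
H^0(Y^{(2)})\longrightarrow H^0(Y^{(3)}),\qquad H^1(Y^{(1)})\longrightarrow H^1(Y^{(2)}).
\]
The spaces $M_6$ and $M_5$ are the orthogonal complements of the two images for the cup product, and $N^3$, $N^2$ are induced by the identity. Hence we need the two images to be non-degenerate. The first is a rational subspace for a positive definite form. The second is the Tate module of an abelian subvariety of the Jacobian of $Y^{(2)}$.
\end{proof}

\begin{lem}\label{lem:dom}
Let $X'\dashrightarrow X$ be a dominant rational map of smooth projective threefolds. If $H^3(X')$ satisfies $(\mathrm{I}_4)$, then so does $H^3(X)$.
\end{lem}
\begin{proof}
Resolve the map by blowing up points and smooth curves in $X'$. This adds to $H^3(X')$ summands of the form $H^1(C)(-1)$, and $H^3(X)$ injects into the result.
\end{proof}

\section{Complements on heights}\label{sec:heights}
\subsection{A residue formula}
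\begin{para}\label{para:weights}
Let $D$ be a smooth projective geometrically connected curve over $k$, and $j\colon D^\circ\hookrightarrow D$ a dense open subscheme. Let $\cM$ be a lisse sheaf on $D^\circ$, pure of weight $-1$, with unipotent local monodromy. For a boundary point $x$, denote the inertia group by $I_x$ and the logarithm of monodromy by $N_x$. Put $H^1_!(\cM)=H^1(\overline{D},j_*\cM)$. By \cite[1.8.1, 3.2.3]{WeilII}, the space $\cM^{I_x}$ has weights $\le-1$, the space $H^1(I_x,\cM)$ has weights $\ge1$, and $H^1_!(\cM)$ is pure of weight $0$. Therefore $H^1_!(\cM)$ is the weight $0$ part of both $H^1_c(\Do,\cM)$ and $H^1(\Do,\cM)$.
\end{para}

\begin{lem}\label{lem:res}
Let $\Lambda\subset\cE'\subset\cE$ be lisse sheaves on $\Do$ with $\cE'/\Lambda=\cM$ and $\cE/\cE'=\Lambda$. Assume that the class $s$ of $\cE/\Lambda$ lies in $H^1_!(\cM)$ and the class $s'$ of $\cE'^\vee$ lies in $H^1_!(\cM^\vee)$. At each boundary point choose a lift $e_x$ of $1$ to the fibre of $\cE$ with $N_xe_x\in\Lambda$. Then
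\[
\sum_xN_xe_x=\langle s',s\rangle,
\]
where $\langle\ ,\ \rangle$ is the cup product multiplied by a universal sign.
\end{lem}
\begin{proof}
The $e_x$ define a lift $\tilde s\in H^1_c(\Do,\cM)$ of $s$. The boundary map $\delta\colon H^1_c(\Do,\cM)\to H^2_c(\Do,\Lambda)=\Lambda$ of $\cE'$ is, up to sign, the cup product with $s'$. On the other hand, the class of $\cE$ in $H^1(\Do,\cE')$ restricts at $x$ to the image of $N_xe_x\in H^1(I_x,\Lambda)=\Lambda$. Compare the triangles $R\Gamma_c\to R\Gamma\to\bigoplus_xR\Gamma(I_x,-)$ for $\Lambda$, $\cE'$ and $\cM$. We find that $\delta\tilde s$ is, up to sign, the image of $(N_xe_x)_x$ in $H^2_c(\Do,\Lambda)$. This image is the sum.
\end{proof}

\subsection{The sign of the height}
\begin{para}\label{para:degen}
We recall the degeneration of a polarized abelian variety over a complete discrete valuation field (\cite[IX]{SGA7}, \cite[II, III]{FC}). Let $T$ be its Tate module and $\psi$ the Weil pairing. Suppose that the reduction is a semi-abelian variety $G$, and let $Y$ be the character group of its torus, tensored with $\Q$. Then $T$ has a filtration with
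\[
W_{-1}=V_\ell G=\Ker N,\qquad W_{-2}=Y^\vee\otimes\Lambda(1)=\Ima N=W_{-1}^\perp .
\]
We identify $T/W_{-1}$ with $Y\otimes\Lambda$ by $\psi$. The form induced by $\psi$ on $\Gr_{-1}$ is the Weil pairing of a polarization of the abelian part of $G$. The \emph{monodromy form} $b(y,y')=\psi(y,Ny')$ on $Y$ is $\Q$-valued, symmetric and definite. We choose the sign in the definition of all Weil pairings so that it is positive definite.

By Raynaud's uniformization, $T$ is the Tate module of a polarized $1$-motive. Each nonzero period $y$ determines a point $P$ of the abelian part and a trivialization $\tau$ of $(P,\lambda P)^*\mathfrak{P}^{-1}$. Here $\lambda$ is the polarization and $\mathfrak{P}$ is the Poincar\'e biextension. The positivity condition on degeneration data says that $\ord\tau>0$.
\end{para}

\begin{lem}[cf.\ \cite{Schneider1}]\label{lem:height}
Let $A$ be an abelian variety over $k(D)$ with semistable reduction and polarization $\lambda$. Send $A(k(D))\otimes\Q$ to $H^1_!(V_\ell A)$ by Kummer theory. Then $\langle t',t\rangle_\psi=\langle\psi(t',\cdot),t\rangle$ is a $\Q$-valued, symmetric, negative definite form on $A(k(D))\otimes\Q$.
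\end{lem}
\begin{proof}
The form is symmetric because $\psi$ is alternating. So it suffices to compute $\langle P,P\rangle_\psi$ for a non-torsion point $P$. After replacing $P$ by a multiple, $P$ and $\lambda P$ extend to the identity components of the N\'eron models. The biextension $\mathfrak{P}$ extends to these \cite[VIII]{SGA7}. The degree of $L=(P,\lambda P)^*\mathfrak{P}$ on $D$ is the N\'eron--Tate pairing of $P$ and $\lambda P$ \cite[III]{MB}, so it is a positive integer.

A nonzero rational section $\tau$ of $L^{-1}$ defines a polarized $1$-motive $[\Z\to G']$, where $G'$ is an extension of $A$ by $\mathbb{G}_m$. Its Tate module $\cE$ is as in Lemma \ref{lem:res}, on a suitable open subset of $D$. We identify its bottom step with $\Lambda$ by $\psi(e,\cdot)$, where $e$ lifts $1$. Then $s=P$ and $s'=\psi(P,\cdot)$.

If $\tau$ generates $L^{-1}$ at $x$, then the image of $1\in\Z$ extends to a section of a semi-abelian scheme near $x$. It is then $\ell$-divisible over the strict henselization, so we can take $N_xe_x=0$. Multiplying $\tau$ by a function adds the Kummer extension of that function. Hence $\psi(e_x,N_xe_x)=\epsilon\ord_x\tau$ for a universal sign $\epsilon$. This local computation also applies to the $1$-motive attached to a period in \ref{para:degen}. There both $\psi(y,Ny)$ and $\ord\tau$ are positive, so $\epsilon=1$. Lemma \ref{lem:res} now gives $\langle P,P\rangle_\psi=-\deg L<0$.
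\end{proof}

\section{Abelian schemes over semistable curves}\label{sec:abelian}
\subsection{Good models}
\begin{para}
Let $B$ be a smooth projective geometrically connected curve over $K$, let $j\colon U\hookrightarrow B$ be a dense open subscheme, and let $A$ be a polarized abelian scheme over $U$. Put
\[
\cT=V_\ell A,\qquad \cV=\cT\otimes\cT,\qquad Q=\psi\otimes\psi .
\]
The form $Q$ is symmetric, and logarithms of monodromy are skew-adjoint for it. For any polarized abelian variety with Tate module $H$, we identify $H\otimes H$ with $\End(H)(1)$ by $a\otimes b\mapsto a\,\psi(b,\cdot)$. Then $Q(f,g)=\Tr(fg^\dagger)$, where $\dagger$ is the Rosati involution. So $Q$ is $\Q$-valued and positive definite on the rational endomorphisms of that abelian variety.
\end{para}

\begin{defn}
A \emph{good model} of $(B,U,A)$ is a regular, proper, strictly semistable model $\cB$ of $B$ such that the following hold:
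\begin{itemize}
\item The components $B_v$ of the special fibre are geometrically connected, and the nodes are $k$-rational.
\item The closure of $B\setminus U$ is a disjoint union of sections.
\item $A$ extends to a semi-abelian scheme $G$ over $\cB$, and $A[\ell^2]$ is constant over $U$.
\end{itemize}
The points where these sections meet the special fibre are called \emph{punctures}. Nodes and punctures are called \emph{special points}, and $B_v^\circ$ is the complement of the special points in $B_v$.
\end{defn}

A good model exists after a finite extension of $K$ and a finite cover of $B$. Indeed, first trivialize $A[\ell^2]$. By Gabber's lemma \cite[1.6]{DeligneB}, $A$ extends to a semi-abelian scheme over an alteration of any proper model. Then apply \cite[Theorem 6.5]{deJong}. For a good model, the monodromy group of $\cT$ is a torsion-free pro-$\ell$ group, and the tori in the fibres of $G$ are split. We fix a good model for the rest of this section.

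\begin{para}\label{para:nearby}
Let $\cF$ be a lisse sheaf on $U$ with pro-$\ell$ monodromy group, whose local monodromy is unipotent along each component of $\cB\setminus U$. The sheaves $\cT$ and $\cV$ are examples. Adjoin a compatible system of $\ell$-power roots of a uniformizer $\pi$. By Abhyankar's lemma, $\cF$ then extends across $B_v^\circ$. We obtain a lisse sheaf $\cF_v$ on $B_v^\circ$ with a monodromy operator $N_v\colon\cF_v\to\cF_v(-1)$.

At a special point $x\in B_v$, take local equations $w$ of $B_v$ and $z$ of the other branch of $\cB\setminus U$. We may assume that $\pi=zw$ at a node and $\pi=w$ at a puncture. Adjoining the $\ell$-power roots of $z$ as well, we obtain a fibre $\cF_x$ with an action of $F$ and two commuting monodromy operators. One is $N_v$. The other is $N_{v'}$ if $x$ is a node joining $B_v$ to $B_{v'}$, and is denoted by $N_\infty$ if $x$ is a puncture. The space $\cF_x$ is also the fibre of $\cF_v$ at the boundary point $x$, with local monodromy
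\[
N_{v,x}=N_{v'}-N_v\quad\text{at a node},\qquad N_{v,x}=N_\infty\quad\text{at a puncture}.
\]
The $0$th nearby cycle sheaf of $j_*\cF$ has stalk $\Ker N_{v,x}$ at $x$. So by proper base change, a section of $\cF$ over $U_{\Kb}$ is the same as a family of sections of $\cF_v$ over $\Bv$ which agree in $\cF_x$ at each node $x$.
\end{para}

\subsection{Positivity at a special point}
\begin{para}\label{para:point}
Let $x$ be a special point, with monodromy operators $N$ and $N'$. Let $A_x$ be the abelian part of $G_x$, put $H_x=V_\ell A_x$, and let $Y_x$ be the rational character group of the torus of $G_x$. For integers $a,b\ge1$, there is a trait through $x$ with uniformizer $\varpi$ on which $w=\varpi^a$ and $z=\varpi^b$. On it, $A$ has reduction $G_x$ and monodromy $aN+bN'$. Apply \ref{para:degen} to these traits. The action of $F$ splits the filtration, so
\[
\cT_x=(Y_x\otimes\Lambda)\oplus H_x\oplus(Y_x^\vee\otimes\Lambda(1)),
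\]
with weights $0,-1,-2$. The operators $N$, $N'$ kill the last two summands and map $Y_x$ to $Y_x^\vee$. The associated forms $b$, $b'$ on $Y_x$ are $\Q$-valued, symmetric and positive semidefinite, and $b+b'$ is positive definite. Put
\[
R^0_x=Y_x\otimes Y_x,\qquad
R^1_x=\End(A_x)_\Q\oplus(Y_x\otimes Y_x^\vee)\oplus(Y_x^\vee\otimes Y_x),\qquad
R^2_x=Y_x^\vee\otimes Y_x^\vee .
\]
By Tate's theorem \cite{Tate}, $F$ is semisimple on $\cV_x$, and $R^i_x\otimes\Lambda=\cV_x^{[q^{-i}]}$. The operators $N$, $N'$ map $R^i_x$ to $R^{i+1}_x$, and $Q$ is $\Q$-valued on $R^i_x\times R^{2-i}_x$. For $c\in R^0_x$, put $\beta_x(c)=Q(NN'c,c)$.
\end{para}

\begin{lem}\label{lem:edge}
\begin{enumerate}
\item We have $\beta_x(c)\ge0$. If $\beta_x(c)=0$, then $c$ is the sum of two elements of $R^0_x$ killed by $N$ and $N'$ respectively.
\item Let $\eta,\eta'\in R^1_x$ and $c\in R^0_x$ satisfy
\[
N\eta=0,\qquad N'\eta'=0,\qquad N\eta'-N'\eta=NN'c .
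\]
Then $Q(\eta,N'c)-Q(\eta',Nc)=\beta_x(c)$. Moreover $Q(\eta'-\eta,\eta'-\eta)+\beta_x(c)\ge0$, with equality only if $\eta=\eta'$ and $\beta_x(c)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The form $\beta_x$ is $b\otimes b'+b'\otimes b$. We may extend scalars to $\mathbb{R}$ and diagonalize $b$ and $b'$ simultaneously. Then $\beta_x(c)=\sum c_{ij}^2(b_ib'_j+b'_ib_j)\ge 0$. Since $b_i+b'_i>0$, the coefficient of $c_{ij}^2$ vanishes only if $b_i=b_j=0$ or $b'_i=b'_j=0$. This proves (i).

(ii) Pairing the last relation with $c$ gives the first formula. Put $M=N+N'$, and $m(c)=Q(M^2c,c)$. Then $m=2(b+b')\otimes(b+b')$ is positive definite, and $m\ge2\beta_x$. The map $M^2\colon R^0_x\to R^2_x$ is bijective. So we have an orthogonal decomposition $R^1_x=R'\oplus MR^0_x$, where $R'$ is the kernel of $M$ on $R^1_x$. The space $R'$ is the orthogonal sum of $\End(A_x)_\Q$ and the space of elements $(1\otimes M-M\otimes1)c$, and such an element has norm $m(c)$. Hence $Q$ is positive definite on $R'$.

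Write $\delta=\eta'-\eta=\delta_0+Mc_1$ with $\delta_0\in R'$. By assumption, $M^2c_1=M\delta=NN'c$. The Cauchy--Schwarz inequality for $\beta_x$ gives
\[
m(c_1)=Q(NN'c,c_1)\le\bigl(\beta_x(c)\beta_x(c_1)\bigr)^{1/2}\le\bigl(\beta_x(c)\,m(c_1)/2\bigr)^{1/2}.
\]
So $m(c_1)\le\beta_x(c)/2$, and
\[
Q(\delta,\delta)+\beta_x(c)=Q(\delta_0,\delta_0)-m(c_1)+\beta_x(c)\ge Q(\delta_0,\delta_0)+\beta_x(c)/2\ge0 .
\]
If the left hand side vanishes, then $\delta_0=0$ and $\beta_x(c)=0$. Then $c_1=0$ as well.
\end{proof}

\subsection{Positivity on a component}
\begin{para}\label{para:comp}
Let $A_v$ and $Y_v$ be the abelian part and the rational character group of $G$ at the generic point of $B_v$. By \ref{para:degen}, the sheaf $\cT_v$ has a filtration $W$ with graded pieces $Y_v\otimes\Lambda$, $H_v=V_\ell A_v$ and $Y_v^\vee\otimes\Lambda(1)$. We give $\cV_v$ the tensor product filtration. It is the weight filtration, and it is also the monodromy filtration of $N_v$ centred at $-2$. In particular:
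\begin{itemize}
\item $\Ker N_v\subset W_{-2}$, $\ \Ker N_v^2=W_{-1}$ and $\Ima N_v^2=W_{-4}$.
\item $N_v\colon\Gr_{-1}\cV_v\to\Gr_{-3}\cV_v$ is bijective.
\end{itemize}
Put $\Gamma_v=H^0(\Bv,\Gr_{-2}\cV_v)$. It has two subspaces of interest. The first is
\[
R_v=\End(A_v)_\Q\oplus(Y_v\otimes Y_v^\vee)\oplus(Y_v^\vee\otimes Y_v).
\]
The operator $F$ is semisimple on $\Gamma_v$, as one sees at a closed point of $B_v^\circ$. So $R_v\otimes\Lambda=\Gamma_v^{[1/q]}$ by the theorem of Zarhin and Mori (\cite{Zarhin}, \cite[XII]{MB}). The second is $C_v\otimes C_v$, where $C_v=H^0(\Bv,H_v)$. The space $C_v$ is the Tate module of the $k(B_v)/k$-trace $A_v^0$ of $A_v$. We polarize $A_v^0$ by pull-back.
\end{para}

\begin{lem}\label{lem:special}
Let $x\in B_v$ be a special point, and filter $\cV_x$ by the fibre of $W$.
\begin{enumerate}
\item This filtration induces on $R^1_x\otimes\Lambda$ a filtration defined over $\Q$. The fibre map $\Gamma_v\to\Gr_{-2}\cV_x$ sends $R_v$ into $\Gr_{-2}R^1_x$.
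\item The fibre map sends $C_v$ into $H_x\subset\Gr_{-1}\cT_x$, and on $C_v$ it is induced by a homomorphism $r_{v,x}\colon A_v^0\to A_x$.
\end{enumerate}
\end{lem}
\begin{proof}
The filtration of $\cT_x$ is given by the kernel and the image of $N_v\colon Y_x\to Y_x^\vee$, which are rational. Over the local ring of $B_v$ at $x$, the generic torus of $G$ extends to a closed subtorus \cite[I, \S2]{FC}. So the rational structure $Y_v^\vee$ is the one induced from $Y_x^\vee$, and dually for $Y_v$. The quotient of $G$ by this torus is the identity component of the N\'eron model of $A_v$. Its special fibre has abelian part $A_x$ and rational cocharacter group $Y_x^\vee/Y_v^\vee$. An endomorphism $f$ of $A_v$ extends to this model, so it acts rationally on the parts of weight $-1$ and $-2$ of $\Gr_{-1}\cT_x$. On the part of weight $0$, it acts as the transpose of $f^\dagger$. This proves (i). The map $A_v^0\to A_v$ also extends to this model, and $C_v$ is pure of weight $-1$. This gives (ii).
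\end{proof}

\begin{para}
Let $\partial\colon\Gamma_v\to H^1(\Bv,\Gr_{-3}\cV_v)$ be the boundary map of $W_{-2}/W_{-4}$. Since $\Gamma_v$ has weight $-2$, the image lies in $H^1_!$ by \ref{para:weights}. The form $Q$ makes $\Gr_{-3}\cV_v$ dual to $\Gr_{-1}\cV_v$. For $\eta',\eta\in\Gamma_v$, we define
\[
\Theta_v(\eta',\eta)=\bigl\langle Q(\partial\eta',\cdot),\,N_v^{-1}\partial\eta\bigr\rangle .
\]
\end{para}

\begin{lem}\label{lem:theta}
\begin{enumerate}
\item On $R_v$, the form $\Theta_v$ is $\Q$-valued and positive semidefinite. If $\eta\in R_v$ and $\Theta_v(\eta,\eta)=0$, then $\partial\eta=0$.
\item There exist a polarized abelian variety $J_v$ over $k$ and a homomorphism $\mu_v\colon A_v^0\to J_v$ such that, for $\eta',\eta\in C_v\otimes C_v$,
\[
\Theta_v(\eta',\eta)=Q\bigl((\mu_v\otimes1)\eta',(\mu_v\otimes1)\eta\bigr)+Q\bigl((1\otimes\mu_v)\eta',(1\otimes\mu_v)\eta\bigr).
\]
Here $Q$ is the tensor product of the relevant Weil pairings. If $(\mu_v\otimes1)\eta$ and $(1\otimes\mu_v)\eta$ vanish, then $\partial\eta=0$.
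\end{enumerate}
\end{lem}
\begin{proof}
We have $\Gr_{-3}\cV_v=(H_v\otimes Y_v^\vee)\oplus(Y_v^\vee\otimes H_v)$. The two summands do not interact in $\Theta_v$, and they play symmetric roles.

(i) The extension $W_{-1}\cT_v$ is the Tate module of a semi-abelian variety over $k(B_v)$. So it is given by the Kummer classes of points of the dual of $A_v$. The same holds for $\cT_v/W_{-2}$, which is dual to it. Hence $\partial$ on $R_v$ factors through the sum of two copies of $A_v(k(B_v))\otimes Y_v^\vee$. For points $t,t'$ and $y,y'\in Y_v$, we have
\[
\bigl\langle Q(t'\otimes N_vy',\cdot),\,t\otimes y\bigr\rangle=\langle t',t\rangle_\psi\,\psi(N_vy',y)=-\langle t',t\rangle_\psi\, b_v(y,y'),
\]
where $b_v$ is the monodromy form. By Lemma \ref{lem:height}, this is a positive definite rational form.

(ii) Pull the semi-abelian variety back to $A_v^0$. It is then given by morphisms from $B_v$ to the dual of $A_v^0$, one for each character of the torus. They induce a homomorphism $\mu_v$ from $A_v^0$ to $J_v=\Pic^0(B_v)\otimes Y_v^\vee$, where we use the lattice of cocharacters in $Y_v^\vee$. Up to sign, $\mu_v$ is the boundary map $C_v\to H^1(\Bv,\Lambda(1))\otimes Y_v^\vee$ of $W_{-1}\cT_v$. Thus $\partial\eta=\pm\bigl((\mu_v\otimes1)\eta+(1\otimes\mu_v)\eta\bigr)$, which proves the last assertion.

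Polarize $J_v$, up to isogeny, by the tensor product of the canonical polarization and $b_v^{-1}$. The cup product on $H^1(\overline{B}_v,\Lambda(1))$ is the canonical Weil pairing up to sign. So the formula for $\Theta_v$ holds up to one overall sign. To find this sign we may assume that $\mu_v\ne0$. Take $\eta=\eta'$ to be the orthogonal projector of $A_v$ onto the image of $A_v^0$. It lies in both $R_v$ and $C_v\otimes C_v$. The right hand side is $2\Tr(\mu_v\mu_v^\dagger)>0$, and the left hand side is non-negative by (i). So the sign is $+$.
\end{proof}

\section{A vanishing theorem for curves}\label{sec:vanishing}
\subsection{Statement}
\begin{defn}
A direct summand $\cP$ of $\cV$ is \emph{admissible} if it satisfies the following condition, after every finite extension of $K$ and finite cover of $B$, and for every good model. For every $v$ and every $\alpha$ which is not a root of unity,
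\[
H^0(\Bv,\Gr_{-2}\cP_v)^{[\alpha/q]}\subset C_v\otimes C_v .
\]
\end{defn}

\begin{thm}\label{thm:van}
Let $\cP$ be a direct summand of $\cV$, and put $M=H^1(B_{\Kb},j_*\cP)$.
\begin{enumerate}
\item No eigenvalue of $F$ on the kernel of $N\colon M\to M$ is a root of unity.
\item If $\cP$ is admissible, then $M$ satisfies $(\mathrm{I}_0)$.
\end{enumerate}
\end{thm}

The proof occupies the rest of this section.

\subsection{The balancing condition}
\begin{para}\label{para:ext}
Let $\xi\in M$ satisfy $N\xi=0$ and $F\xi=\alpha\xi$, where $\alpha$ has weight $0$. Assume that $\alpha$ is a root of unity or that $\cP$ is admissible. We must prove that $\xi=0$.

Pull-back to a finite cover of $B$ is injective on $M$. So we may assume that there is a good model and that $U(K)\neq\varnothing$. We may also assume that $G_K$ acts on $\xi$ through the unramified character $\Lambda_\alpha$ on which $F$ acts by $\alpha$. After an unramified extension, $\alpha$ is congruent to $1$ modulo the maximal ideal of $\overline{\Z}_\ell$, and $\alpha$ is either $1$ or not a root of unity.

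The class $\xi$ is a $G_K$-invariant element of $H^1(U_{\Kb},\cP\otimes\Lambda_\alpha^{-1})$. The obstruction to descending it to $U$ lies in the kernel of
\[
H^2\bigl(G_K,H^0(U_{\Kb},\cP)\otimes\Lambda_\alpha^{-1}\bigr)\longrightarrow H^2(U,\cP\otimes\Lambda_\alpha^{-1}).
\]
The sheaf $\cP$ is geometrically semisimple, so its geometrically constant part is a direct summand. Restriction to a $K$-point then shows that this kernel is zero. We obtain an extension of $\Lambda_\alpha$ by $\cP$ on $U$. Push it out to an extension
\[
0\longrightarrow\cV\longrightarrow\cE\longrightarrow\Lambda_\alpha\longrightarrow0 .
\]
The sheaf $\cE$ satisfies the conditions of \ref{para:nearby}. It suffices to show that $\cE$ splits over $U_{\Kb}$.

Since $\xi$ comes from $j_*\cP$, at each puncture $x$ there is a lift $e_{\infty,x}\in\cE_x$ of $1$ with $N_\infty e_{\infty,x}=0$. Taking its component in $\cE_x^{[\alpha]}$, we may assume that it lies in that space.
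\end{para}

\begin{para}
The sheaf $\cE_v$ has weights $\le0$. Hence $N_v\cE_v\subset W_{-2}\cV_v$ and $N_v^2\cE_v\subset W_{-4}\cV_v=N_v^2\cV_v$. So $\cE'_v=\Ker(N_v^2\colon\cE_v\to\cV_v)$ is an extension
\[
0\longrightarrow W_{-1}\cV_v\longrightarrow\cE'_v\longrightarrow\Lambda_\alpha\longrightarrow0 .
\]
Let $s_v\in H^1_!(\Gr_{-1}\cV_v)$ be the class of $\cE'_v/W_{-2}$; it lies in $H^1_!$ because it has weight $0$. The operator $N_v$ maps $\cE'_v/W_{-2}$ to $W_{-2}/W_{-4}$. So it sends $1\in\Lambda_\alpha$ to an element $h_v\in\Gamma_v^{[\alpha/q]}$, and
\begin{equation}\label{eq:s}
N_vs_v=\partial h_v .
\end{equation}
By construction, $h_v$ is a section of $\Gr_{-2}\cP_v$.

At each special point $x\in B_v$, the class $s_v$ is locally trivial. So we can choose a lift $e_{v,x}\in\cE_x^{[\alpha]}$ of $1$ such that
\[
N_v^2e_{v,x}=0,\qquad N_{v,x}e_{v,x}\in W_{-2}\cV_x .
\]
\end{para}

\begin{lem}\label{lem:balance}
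For every $\eta\in\Gamma_v$, we have
\[
\sum_{x}Q(\eta,N_{v,x}e_{v,x})=\Theta_v(\eta,h_v),
\]
where $x$ runs over the special points of $B_v$.
\end{lem}
\begin{proof}
We may assume that $\eta\ne0$. Apply Lemma \ref{lem:res} to the quotient of $\cE'_v$ by the kernel of $Q(\eta,\cdot)\colon W_{-2}\cV_v\to\Lambda$. The middle graded piece is $\Gr_{-1}\cV_v$, and $s=s_v=N_v^{-1}\partial h_v$ by \eqref{eq:s}. The form $Q$ identifies the dual of $W_{-1}/\Ker Q(\eta,\cdot)$ with the inverse image of $\Lambda\eta$ in $W_{-2}/W_{-4}$. Hence $s'=Q(\partial\eta,\cdot)$.
\end{proof}

\subsection{The energy vanishes}
\begin{prop}\label{prop:energy}
\begin{enumerate}
\item We have $\partial h_v=0$ for every $v$.
\item At each special point $x$, there is a lift $e_x\in\cE_x^{[\alpha]}$ of $1$ such that $N_v^2e_x=0$ and $N_{v,x}e_x=0$ for every $v$ with $x\in B_v$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof when $\alpha=1$]
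Order the two branches $(v,v')$ at each special point, with $v'=\infty$ at a puncture. Let $\mathsf{S}$ be the $\Q$-vector space of families
\[
\zeta=\bigl((\eta_v),(\eta_{v,x}),(c_x)\bigr),\qquad \eta_v\in R_v,\quad \eta_{v,x}\in R^1_x,\quad c_x\in R^0_x,
\]
which satisfy the two conditions below. We put $\eta_{\infty,x}=0$.
\begin{itemize}
\item For each component $B_v$ and special point $x\in B_v$, we have $N_v\eta_{v,x}=0$, and the class of $\eta_{v,x}$ in $\Gr_{-2}\cV_x$ is the fibre of $\eta_v$.
\item At each special point, $N_v\eta_{v',x}-N_{v'}\eta_{v,x}=N_vN_{v'}c_x$.
\end{itemize}
These linear conditions are defined over $\Q$, by \ref{para:point} and Lemma \ref{lem:special} (i). The extension $\cE$ gives an element $\zeta_\cE\in\mathsf{S}\otimes\Lambda$, namely
\[
\eta_v=h_v,\qquad \eta_{v,x}=N_ve_{v,x},\qquad c_x=e_{v',x}-e_{v,x}.
\]

For $\tilde\zeta,\zeta\in\mathsf{S}$, we define $\Phi_x(\tilde\zeta,\zeta)$ at a node by
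\[
\Phi_x(\tilde\zeta,\zeta)=Q(\tilde\eta_{v',x}-\tilde\eta_{v,x},\,\eta_{v',x}-\eta_{v,x})+Q(\tilde\eta_{v,x},N_{v'}c_x)-Q(\tilde\eta_{v',x},N_vc_x),
\]
and at a puncture by $\Phi_x(\tilde\zeta,\zeta)=Q(\tilde\eta_{v,x},N_\infty c_x)$. Put
\[
\Phi(\tilde\zeta,\zeta)=\sum_v\Theta_v(\tilde\eta_v,\eta_v)+\sum_x\Phi_x(\tilde\zeta,\zeta).
\]
This is a $\Q$-valued bilinear form on $\mathsf{S}$.

We claim that $\Phi(\tilde\zeta,\zeta_\cE)=0$ for every $\tilde\zeta$. For the family $\zeta_\cE$, at a node we have
\[
N_{v,x}e_{v,x}=\eta_{v',x}-\eta_{v,x}-N_{v'}c_x,\qquad N_{v',x}e_{v',x}=\eta_{v,x}-\eta_{v',x}+N_vc_x,
\]
and at a puncture we have $N_{v,x}e_{v,x}=-N_\infty c_x$. Sum Lemma \ref{lem:balance} over $v$ with $\eta=\tilde\eta_v$. Since $N_{v,x}e_{v,x}\in W_{-2}$, we may replace $\tilde\eta_v$ by $\tilde\eta_{v,x}$ on the left hand side. The terms at $x$ then add up to $-\Phi_x(\tilde\zeta,\zeta_\cE)$. This proves the claim.

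So $\zeta_\cE$ is a $\Lambda$-linear combination of elements $\zeta\in\mathsf{S}$ with $\Phi(\mathsf{S},\zeta)=0$. Each such $\zeta$ satisfies $\Phi(\zeta,\zeta)=0$. By Lemma \ref{lem:edge} (ii), $\Phi_x(\zeta,\zeta)$ equals $Q(\eta_{v',x}-\eta_{v,x},\eta_{v',x}-\eta_{v,x})+\beta_x(c_x)$ at a node, and $\beta_x(c_x)$ at a puncture. By Lemma \ref{lem:edge} and Lemma \ref{lem:theta} (i), every term of $\Phi(\zeta,\zeta)$ is non-negative. So every term vanishes, and we obtain
\[
\partial\eta_v=0,\qquad \eta_{v,x}=\eta_{v',x}\ \text{ at each node},\qquad c_x\in\Ker N_v+\Ker N_{v'} .
\]
These conditions are linear, so they hold for $\zeta_\cE$. This gives (i).

For (ii), write $c_x=c'+c''$ in $R^0_x\otimes\Lambda$, with $N_{v'}c'=0$ and $N_vc''=0$. Put $e_x=e_{v,x}+c''=e_{v',x}-c'$. Then $N_ve_x=\eta_{v,x}$ and $N_{v'}e_x=\eta_{v',x}$. These two elements are equal at a node, and the second is zero at a puncture. So $e_x$ has the required properties.
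\end{proof}

\begin{proof}[Proof when $\alpha$ is not a root of unity]
The operator $F$ acts trivially on the weight $0$ part of $\cV_x$. So there is a unique lift $e_x\in\cE_x^{[\alpha]}$ of $1$, and it equals $e_{v,x}$ for every branch $v$ at $x$. In particular, $N_\infty e_x=0$ at a puncture.

By admissibility, $h_v\in C_v\otimes C_v$. The element $N_ve_x$ lies in $\cV_x^{[\alpha/q]}\subset H_x\otimes H_x$, and it lifts the fibre of $h_v$. So $N_ve_x=(r_{v,x}\otimes r_{v,x})h_v$ by Lemma \ref{lem:special} (ii). For a node $x$ and $\eta=(\eta_v)\in\bigoplus_vC_v\otimes C_v$, put
\[
d_x\eta=(r_{v',x}\otimes r_{v',x})\eta_{v'}-(r_{v,x}\otimes r_{v,x})\eta_v .
\]
With $h=(h_v)$, we have $N_{v,x}e_x=d_xh$. Summing Lemma \ref{lem:balance} over $v$, we get
\begin{equation}\label{eq:lap}
\sum_{x\ \mathrm{node}}Q(d_x\eta,d_xh)+\sum_v\Theta_v(\eta_v,h_v)=0\qquad\text{for every }\eta .
\end{equation}

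Let $\mathbf{A}$ be the product of all the $A_v^0$, $J_v$ and $A_x$, with the product polarization. The algebra $\mathsf{R}=\End(\mathbf{A})_\Q\otimes\End(\mathbf{A})_\Q$ acts on $V_\ell\mathbf{A}\otimes V_\ell\mathbf{A}$. Adjunction for $Q$ is the tensor square of the Rosati involution, which is a positive involution $\dagger$ of $\mathsf{R}$. Extend the maps $d_x$, $\mu_v\otimes1$ and $1\otimes\mu_v$ by zero on the other summands. They become elements $f_1,\dots,f_n$ of $\mathsf{R}$. By Lemma \ref{lem:theta} (ii), equation \eqref{eq:lap} says that $\Delta h=0$, where $\Delta=\sum f_i^\dagger f_i$.

If $r\in\mathsf{R}$ and $\Delta r=0$, then $\sum(f_ir)^\dagger(f_ir)=0$, so $f_ir=0$ for all $i$. Since $\mathsf{R}$ is semisimple, it follows that $f_i\in\mathsf{R}\Delta$. Hence $f_ih=0$ for all $i$. The equations $d_xh=0$ give (ii). The others give (i), by Lemma \ref{lem:theta} (ii).
\end{proof}

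\begin{para}
We now finish the proof of Theorem \ref{thm:van}. The elements $e_x$ of Proposition \ref{prop:energy} split $\cE'_v$ locally at the boundary of $B_v^\circ$. So they define a class
\[
\tilde s_v\in H^1_c(\Bv,W_{-1}\cV_v)^{[\alpha]},
\]
which vanishes if and only if $\cE'_v$ has a section over $\Bv$ lifting $1$ and equal to $e_x$ at each special point.

The group $H^1_c(\Bv,W_{-2}\cV_v)$ has weights $\le-1$ \cite[3.3.4]{WeilII}. Together with \ref{para:weights}, this shows that the weight $0$ part of $H^1_c(\Bv,W_{-1}\cV_v)$ injects into $H^1_!(\Gr_{-1}\cV_v)$. The image of $\tilde s_v$ is $s_v$, which is zero by \eqref{eq:s} and Proposition \ref{prop:energy} (i). So $\tilde s_v=0$ for every $v$. The resulting sections agree at the nodes. By \ref{para:nearby}, they split $\cE$ over $U_{\Kb}$. Hence $\xi=0$. \qed
\end{para}

\section{Admissible sheaves}\label{sec:admissible}
\subsection{Elliptic curves}
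\begin{prop}\label{prop:ell}
Let $A=E\times A'$, where $E$ is an elliptic curve over $U$. Then $\cP=V_\ell E\otimes V_\ell A'$ is admissible.
\end{prop}
\begin{proof}
Fix a good model, a component $B_v$, and a number $\alpha$ which is not a root of unity. Let $E_v$ and $A'_v$ be the abelian parts of the reductions along $B_v$. The $\alpha/q$-eigenspace in question lies in $H^0(\Bv,V_\ell E_v\otimes V_\ell A'_v)$. There is nothing to prove if $E_v=0$. If $E_v$ has constant $j$-invariant, its geometric monodromy is finite, and so trivial because of the level structure. Then the whole space is contained in $C_v\otimes C_v$.

Suppose that the $j$-invariant is not constant. We show that the eigenspace is zero. The sheaf $V_\ell E_v$ is geometrically irreducible \cite{Igusa}, so an eigenvector gives an injection $V_\ell E_v\otimes\Lambda_\alpha\to V_\ell A'_v$. Take a closed point of $B_v^\circ$, of degree $d$, at which $E_v$ is ordinary. Take any $p$-adic valuation $\nu$ of $\overline{\Q}$ with $\nu(q^d)=1$. The Frobenius eigenvalues on $V_\ell E_v$ at this point have valuations $0$ and $-1$. Those on $V_\ell A'_v$ have valuations in $[-1,0]$. Therefore $\nu(\alpha)=0$. As $\alpha^d$ is a quotient of Weil numbers of the same weight, Kronecker's theorem shows that $\alpha$ is a root of unity. This is a contradiction.
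\end{proof}

\subsection{Abelian surfaces and K3 surfaces}
\begin{lem}\label{lem:k3}
Let $S$ be a K3 surface or an abelian surface over $K$. Suppose that $F$ has an eigenvalue $\gamma$ on $H^2(S)(1)$ which has weight $0$ and is not a root of unity. Then every eigenvalue is, up to a root of unity, either $1$ or a conjugate of $\gamma$ over $\Q$.
\end{lem}
\begin{proof}
The assertion is unchanged by a finite extension of $K$. Passing to the Kummer surface, we may assume that $S$ is a K3 surface. We may also assume that $H^2(S_{\Kb},\Q_p(1))$ is semistable; let $\mathbf{D}$ be its filtered $(\varphi,N)$-module, and write $q=p^a$. By \cite{Ochiai}, the alternating sums of traces on $\ell$-adic and $p$-adic cohomology agree and are integers. Since $H^1(S)=0$, the characteristic polynomial of $F$ is rational and equals that of $\varphi^a$ on $\mathbf{D}$.

The Newton polygon of $\mathbf{D}$ lies above the Hodge polygon, so the sum of the negative slopes is at least $-1$. The total slope of each subisocrystal is an integer. Hence the part of negative slope is zero or a simple isocrystal. Its endomorphisms form a division algebra, which contains $\varphi^a$. So all eigenvalues of negative valuation are conjugate.

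The set of eigenvalues is stable under conjugation and under inversion. Let $\delta$ be an eigenvalue which is not a root of unity. By Kronecker's theorem, $\delta$ or $\delta^{-1}$ has a conjugate of negative valuation. The same holds for $\gamma$, and $\gamma^{-1}=\overline{\gamma}$ is conjugate to $\gamma$. Therefore $\delta$ is conjugate to $\gamma$.
\end{proof}

\begin{prop}\label{prop:k3}
Let $f\colon S\to U$ be a smooth projective family of abelian surfaces or K3 surfaces. After shrinking $U$, passing to a finite cover and extending $K$, there exist a polarized abelian scheme $A$ over $U$ and an admissible direct summand $\cP$ of $\cV$ such that $R^2f_*\Lambda(2)$ is isomorphic to $\cP$ or to $\cP\oplus\Lambda(1)$.
\end{prop}
\begin{proof}
For abelian surfaces, take $A=\Pic^0(S/U)$ and $\cP=\bigwedge^2\cT$.

For K3 surfaces, let $P$ be the primitive part of $R^2f_*\Lambda(1)$, which has rank $21$. We use the Kuga--Satake construction in families (\cite[\S6]{DeligneK3}, \cite{Rizov}). After a finite cover and a finite extension of $K$, it provides a polarized abelian scheme $A$ over $U$, a semisimple $\Q$-algebra $\mathsf{C}$ of endomorphisms of $A$, and an isomorphism $\mathrm{Cl}^+(P)\cong\End_{\mathsf{C}}(\cT)$ of sheaves of algebras on $U$. The even Clifford algebra has the direct summand $\bigwedge^{20}P\cong P\otimes\det P$, and we may assume that $\det P$ is trivial. So $\cP=P(1)$ is a direct summand of $\End(\cT)(1)=\cV$.

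In both cases, an element of the monodromy group of $\cT$ which preserves $\psi$ and acts trivially on $\cP$ is $\pm1$. For $\bigwedge^2$ this is clear. In the K3 case, such an element is central in $\End_{\mathsf{C}}(\cT)$, which is a matrix algebra because $21$ is odd.

Now fix a good model. Suppose that $H^0(\Bv,\Gr_{-2}\cP_v)^{[\alpha/q]}\ne0$, where $\alpha$ is not a root of unity. A closed point $y\in B_v^\circ$ of degree $d$ lifts to a point of $U$ over the unramified extension of degree $d$. The Frobenius $F_y$ has the eigenvalue $\alpha^d$ on $\cP_v(-1)$. By Lemma \ref{lem:k3}, all its eigenvalues have the form $\omega$ or $\omega\alpha_i^d$, where $\omega$ is a root of unity and $\alpha_i$ is a conjugate of $\alpha$. The degrees of these numbers over $\Q$ are bounded, so $\omega^m=1$ for some $m\ge 1$ independent of $y$.

In particular $\cP_v$ is pure, and so $N_v=0$ on $\cP_v$. By Chebotarev's theorem, each $g\in\pi_1(\Bv)$ is a limit of Frobenius elements whose degrees $d$ tend to $0$ in $\widehat{\Z}$. Then $\alpha_i^d$ tends to $1$ $\ell$-adically, and so $g^m$ is unipotent on $\cP_v$. Since $\cP_v$ is geometrically semisimple \cite[3.4.1]{WeilII}, its geometric monodromy group is finite.

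By the third paragraph of this proof, $N_v=0$ on $\cT_v$, and the geometric monodromy group of $\cT_v$ is finite. It is trivial because of the level structure. Hence $\Gamma_v=C_v\otimes C_v$, and $\cP$ is admissible.
\end{proof}

\section{Weight-monodromy and $\ell$-independence for threefolds}\label{sec:final}
\subsection{The weight-monodromy conjecture}
\begin{prop}\label{prop:fib}
Let $f\colon X\to B$ be a surjective morphism from a smooth projective threefold to a smooth curve. Assume that the generic fibre is a K3 surface, an abelian surface, or the product of an elliptic curve and a smooth projective geometrically connected curve. Then $H^3(X)$ satisfies $(\mathrm{I}_4)$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:dom} and resolution of singularities, we may replace $B$ by a finite cover. So, by Proposition \ref{prop:ell} and Proposition \ref{prop:k3}, we may assume that there is an affine open subset $U\subset B$ over which $f$ is smooth and
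\[
R^2f_*\Lambda(2)\cong\cP\oplus\Lambda(1)^{\oplus r}
\]
with $\cP$ admissible. In the product case, $\cP=V_\ell E\otimes V_\ell\Pic^0(C)$ and $r=2$.

Put $X_U=f^{-1}(U)$, and let $Z$ be a resolution of $X\setminus X_U$. The kernel of $H^3(X)\to H^3(X_U)$ is the image of the Gysin map from $H^1(Z)(-1)$ \cite[8.2.8]{HodgeIII}. The Gysin map is a morphism of Hodge structures, so its kernel corresponds to an abelian subvariety of $\Pic^0(Z)$. Thus its image is a twist of the Tate module of an abelian variety, and is monodromy-pure of weight $3$.

Next consider the exact sequence
\[
0\longrightarrow H^1(U_{\Kb},R^2f_*\Lambda)\longrightarrow H^3(X_U)\longrightarrow H^0(U_{\Kb},R^3f_*\Lambda)\longrightarrow0 .
\]
The right hand term embeds in $H^3$ of a smooth fibre, which is a surface. So it satisfies $(\mathrm{I}_4)$. By the decomposition theorem \cite[6.2.5]{BBD}, the image of $H^3(X)$ meets the left hand term in
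\[
H^1(B_{\Kb},j_*R^2f_*\Lambda)=H^1(B_{\Kb},j_*\cP)(-2)\oplus H^1(B)(-1)^{\oplus r}.
\]
This satisfies $(\mathrm{I}_4)$ by Theorem \ref{thm:van} (ii). Since $(\mathrm{I}_4)$ passes to subrepresentations and extensions, the proposition follows.
\end{proof}

\begin{thm}\label{thm:wm}
Let $X$ be a smooth projective geometrically connected threefold over $K$ which is covered by curves or surfaces not of general type. Then $H^i(X)$ is monodromy-pure of weight $i$ for every $i$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:four}, it suffices to prove $(\mathrm{I}_4)$ for $H^3(X)$. By Lemma \ref{lem:dom}, we may replace $X$ by any smooth projective threefold which dominates it. So we may assume that $X$ itself has a fibration whose generic fibre is not of general type. We may also extend the function field of the base finitely, and replace the generic fibre by a birational model or a finite cover.

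Suppose first that the fibre is a surface. If its Kodaira dimension is $0$, it is dominated by a K3 surface or an abelian surface, and Proposition \ref{prop:fib} applies. Otherwise it is ruled or elliptic, and we are reduced to a fibration in curves of genus at most $1$.

So suppose that the generic fibre is $\mathbb{P}^1$ or an elliptic curve $E$ over the function field $L$ of a surface. If it is $\mathbb{P}^1$, or if $j(E)$ is constant, then $X$ is dominated by the product of a surface and a curve. The K\"unneth formula settles this case. Otherwise, after extending $L$, we may assume that $E$ is the base change of an elliptic curve $E_0$ over $\Kb(j(E))$. The algebraic closure of $\Kb(j(E))$ in $L$ is the function field of a curve $B$, and $L$ is the function field of a geometrically connected curve $C$ over $\Kb(B)$. Then $X$ is birational to a threefold over $B$ with generic fibre $E_0\times C$, and Proposition \ref{prop:fib} applies again.
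\end{proof}

\subsection{$\ell$-independence}\label{subsec:ind}
\begin{thm}\label{thm:ind}
Let $X$ be as in Theorem \ref{thm:wm}, and let $i$ be an integer. For every $\sigma\in W_K^+$, the trace of $\sigma$ on $H^i(X_{\Kb},\Q_\ell)$ is an integer independent of $\ell\ne p$. For primes $\ell,\ell'\neq p$, every isomorphism $\overline{\Q}_\ell\cong\overline{\Q}_{\ell'}$ identifies the Frobenius-semisimplified Weil--Deligne representations of $H^i(X_{\Kb},\overline{\Q}_\ell)$ and $H^i(X_{\Kb},\overline{\Q}_{\ell'})$.
\end{thm}
\begin{proof}
By the easy addition inequality, $X$ has Kodaira dimension less than $3$. Tankeev \cite{Tankeev} proved the standard conjecture of Lefschetz type for all such complex threefolds. Choose an isomorphism $\Kb\cong\mathbb{C}$. We obtain a cycle $\Pi_i$ with rational coefficients on $(X\times X)_{\Kb}$ which induces the $i$th K\"unneth projector for every $\ell$. Averaging over its conjugates, we may assume that $\Pi_i$ is defined over $K$.

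By \cite[Theorem 0.1]{TSaito}, the alternating sum of the traces of $\sigma$ composed with an algebraic correspondence is rational and independent of $\ell$. For $\Pi_i$, this sum is $(-1)^i\Tr(\sigma;H^i(X))$. The eigenvalues of $\sigma$ are algebraic integers \cite{Ochiai}, so the trace is an integer.

These traces determine the semisimplification of $H^i(X)$ as a representation of the Weil group. A Frobenius-semisimple monodromy-pure Weil--Deligne representation is determined by its underlying representation of the Weil group \cite[Lemma 1.4]{TY}. So the second assertion follows from Theorem \ref{thm:wm}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem{deJong} A.~J.~de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).
\bibitem{HodgeI} P.~Deligne, \emph{Th\'eorie de Hodge I}, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970).
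\bibitem{DeligneK3} P.~Deligne, \emph{La conjecture de Weil pour les surfaces K3}, Invent. Math. 15 (1972).
\bibitem{HodgeIII} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES 44 (1974).
\bibitem{WeilII} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem{DeligneB} P.~Deligne, \emph{Preuve des conjectures de Tate et de Shafarevitch}, S\'eminaire Bourbaki, exp.~616, Ast\'erisque 121--122 (1985).
\bibitem{deShalit} E.~de Shalit, \emph{The $p$-adic monodromy-weight conjecture for $p$-adically uniformized varieties}, Compositio Math. 141 (2005).
\bibitem{FC} G.~Faltings, C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem{SGA7} A.~Grothendieck et al., \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 I)}, Lecture Notes in Math. 288 (1972).
\bibitem{HZ} D.~Hansen, B.~Zavyalov, \emph{Arithmetic properties of $\ell$-adic \'etale cohomology and nearby cycles of rigid analytic spaces}, arXiv:2301.01800.
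\bibitem{Igusa} J.~Igusa, \emph{Fibre systems of Jacobian varieties III}, Amer. J. Math. 81 (1959).
\bibitem{ItoZou} K.~Ito, H.~Zou, \emph{Semisimplicity, purity and Mumford--Tate conjecture for hyper-K\"ahler varieties}, arXiv:2610.07890.
\bibitem{Ito3} T.~Ito, \emph{Weight-monodromy conjecture for certain threefolds in mixed characteristic}, Int. Math. Res. Not. (2004), no.~2.
\bibitem{ItoU} T.~Ito, \emph{Weight-monodromy conjecture for $p$-adically uniformized varieties}, Invent. Math. 159 (2005).
\bibitem{Mieda} Y.~Mieda, \emph{On $\ell$-independence for the \'etale cohomology of rigid spaces over local fields}, Compositio Math. 143 (2007).
\bibitem{MB} L.~Moret-Bailly, \emph{Pinceaux de vari\'et\'es ab\'eliennes}, Ast\'erisque 129 (1985).
\bibitem{Nakkajima} Y.~Nakkajima, \emph{A wide class of new examples where the monodromy-weight conjecture holds}, arXiv:2612.24613.
\bibitem{Ochiai} T.~Ochiai, \emph{$\ell$-independence of the trace of monodromy}, Math. Ann. 315 (1999).
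\bibitem{RZ} M.~Rapoport, T.~Zink, \emph{\"Uber die lokale Zetafunktion von Shimuravariet\"aten. Monodromiefiltration und verschwindende Zyklen in ungleicher Charakteristik}, Invent. Math. 68 (1982).
\bibitem{Rizov} J.~Rizov, \emph{Kuga--Satake abelian varieties of K3 surfaces in mixed characteristic}, J. Reine Angew. Math. 648 (2010).
\bibitem{MSaito} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988).
\bibitem{TSaito} T.~Saito, \emph{Weight spectral sequences and independence of $\ell$}, J. Inst. Math. Jussieu 2 (2003).
\bibitem{Schneider1} P.~Schneider, \emph{Zur Vermutung von Birch und Swinnerton-Dyer \"uber globalen Funktionenk\"orpern}, Math. Ann. 260 (1982).
\bibitem{Schneider2} P.~Schneider, \emph{The cohomology of local systems on $p$-adically uniformized varieties}, Math. Ann. 293 (1992).
\bibitem{Scholze} P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).
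\bibitem{ST} J.-P.~Serre, J.~Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. 88 (1968).
\bibitem{Tankeev} S.~G.~Tankeev, \emph{On the standard conjecture of Lefschetz type for complex projective threefolds. II}, Izv. Math. 75 (2011), 1047--1062.
\bibitem{Tate} J.~Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. 2 (1966).
\bibitem{TY} R.~Taylor, T.~Yoshida, \emph{Compatibility of local and global Langlands correspondences}, J. Amer. Math. Soc. 20 (2007).
\bibitem{Wear} P.~Wear, \emph{Perfectoid covers of abelian varieties and the weight-monodromy conjecture}, arXiv:2303.05610.
\bibitem{Zarhin} Yu.~G.~Zarhin, \emph{Endomorphisms of abelian varieties over fields of finite characteristic}, Math. USSR Izv. 9 (1975).
\end{thebibliography}
\end{document}
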